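# Leray's flux problem in three dimensions beyond axial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The steady Navier–Stokes Dirichlet problem with arbitrary boundary fluxes is known to be solvable for axisymmetric data. We replace the continuous symmetry by a finite one. In an axisymmetric Lipschitz domain, invariance of the data under one rotation of large order $m$ suffices, and the tangential boundary velocity and the force may be exponentially large in $m$. If the data have $m$ mirror planes, or if the holes meet the axis, then the required $m$ depends on the data only through the fluxes. With Navier slip conditions of small slip length, we solve the flux problem in every smooth bounded three-dimensional domain, without any symmetry.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain with outer normal $n$. Let $O_0,\dots,O_N$ be the components of $\mathbb R^3\setminus\bar\Omega$, with $O_0$ unbounded. Fix a ball $B_R=\{|x|<R\}$ containing $\bar\Omega$. After scaling the viscosity to $1$, the problem is
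$$-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0\quad\text{in }\Omega,\tag{1.1}$$
$$u=a\quad\text{on }\partial\Omega.\tag{1.2}$$
Put $F_j=\int_{\partial O_j}a\cdot n$. We call the data *admissible* if $a\in H^{1/2}(\partial\Omega)$, $f\in H^{-1}(\Omega)$ and $\sum_jF_j=0$. A *solution* is a weak solution $u\in H^1(\Omega)$. Leray's problem asks whether all admissible data have a solution.

### Previous results

Leray [14] proved existence when every $F_j$ vanishes. Small fluxes are also allowed [6, 13], and there are perturbative results near potential flows [5].

Korobkov, Pileckas and Russo [10] treated axisymmetric Lipschitz domains, axisymmetric $a$ and $f=0$. They allowed arbitrary fluxes through the boundary components meeting the axis. The remaining fluxes had to be small or, if there is only one, of a prescribed sign.

In [11] the same authors removed all flux restrictions for planar and axisymmetric problems with $C^2$ boundary, $a\in H^{3/2}$ and $f\in H^1$. Korobkov, Lyu and Weng [12] treated helical symmetry. The strongest result in the setting of [10] is due to Zhang [17]: all admissible axisymmetric data in an axisymmetric Lipschitz domain have a solution.

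All these three-dimensional large-data, large-flux theorems use a continuous symmetry, which reduces the equations to two independent variables.

### New results

Let $G\subset O(3)$ be a closed group preserving $\Omega$. A field $u$ is *$G$-symmetric* if $u(Sx)=Su(x)$ for all $S\in G$. Let $\mathbb Z_m$ be generated by the rotation through $2\pi/m$ about the $x_3$-axis. Let $\mathbb D_m$ be generated by $\mathbb Z_m$ and the reflection $x_2\mapsto-x_2$.

**Theorem 1.** *Let $\Omega$ be axisymmetric and let $\Lambda>0$. There is $\varepsilon=\varepsilon(\Omega,\Lambda)>0$ with the following property. Let $m\ge1/\varepsilon$, and let $(a,f)$ be admissible $\mathbb Z_m$-symmetric data such that, for some $f_1\in L^2(\Omega)$,*
$$\|a\cdot n\|_{L^3(\partial\Omega)}\le\Lambda,\qquad \|a\|_{H^{1/2}}+\|f_1\|_{L^2}\le e^{\varepsilon m},\qquad \|f-f_1\|_{H^{-1}}\le\varepsilon .\tag{1.3}$$
*Then (1.1)–(1.2) has a solution.*

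The next two theorems put no bound on the data other than on the fluxes.

**Theorem 2.** *Let $\Omega$ be axisymmetric and let $\Lambda>0$. There is $m_0(\Omega,\Lambda)$ such that, for $m\ge m_0$, all admissible $\mathbb D_m$-symmetric data with $\max_j|F_j|\le\Lambda$ have a solution.*

**Theorem 3.** *Let $\Omega$ be invariant under $\mathbb Z_m$, but not necessarily axisymmetric. Let $\rho>0$, and let $\mathcal A$ be the set of $j\ge1$ such that $O_j$ contains a ball of radius $\rho$ centred on the axis. All admissible $\mathbb Z_m$-symmetric data satisfying*
$$C_1m^{-1/6}\sum_{j\in\mathcal A}|F_j|+C_0\sum_{j\ge1,\ j\notin\mathcal A}|O_j|^{-1/3}|F_j|<1\tag{1.4}$$
*have a solution. Here $C_0$ is absolute and $C_1$ depends only on $R$ and $\rho$.*

In Theorems 1–3, if $\Omega$ and the data are symmetric under a larger closed group $G$, then the solution can be taken $G$-symmetric.

Axisymmetric admissible data always satisfy (1.3). Indeed, $H^{1/2}(\partial\Omega)\subset L^3(\partial\Omega)$, so we can choose first $\Lambda$, then $f_1$ by density, and finally $m$ large. Thus Theorem 1 contains the main theorem of [10] and the three-dimensional theorems of [11] and [17]. Their statements about flows without swirl correspond to $G=O(2)$.

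Theorem 1 is not a perturbation of those results. For large $m$ one may add to $a$ the field $e^{\varepsilon m/2}\cos(m\theta)\chi(r)e_\theta$, where $\chi\in C_c^\infty(0,\infty)$ and $(r,\theta,z)$ are cylindrical coordinates.

Our last theorem needs no symmetry. It concerns the Navier conditions
$$u\cdot n=a_*,\qquad \big((\nabla u+\nabla u^T)n\big)_\tau+\beta u_\tau=b_*\quad\text{on }\partial\Omega,\tag{1.5}$$
where $\tau$ denotes the tangential part. For $a_*=a\cdot n$ and $b_*=\beta a_\tau$, these conditions relax (1.2) by a slip length $1/\beta$. Let $\kappa>0$ be the maximum of the principal curvatures of $\partial\Omega$, signed so that a ball has positive curvature.

**Theorem 4.** *Let $\Omega\subset\mathbb R^3$ be any smooth bounded domain, and let $\beta>2\kappa$ be constant. Let $f\in L^2(\Omega)$, let $b_*\in H^{1/2}(\partial\Omega)$ be tangential, and let $a_*\in H^{3/2}(\partial\Omega)$ satisfy $\int_{\partial\Omega}a_*=0$. Then (1.1), (1.5) has a solution $(u,p)\in H^2(\Omega)\times H^1(\Omega)$.*

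Galdi and Yamamoto [7] proved the planar analogue for $\beta\ge2\kappa$. They point out that their argument does not directly apply in three dimensions, even when all fluxes vanish.

We do not solve the Dirichlet problem without symmetry: our estimates for Theorem 4 are not uniform as $\beta\to\infty$. The constants $\varepsilon$ and $m_0$ come from compactness and are not explicit.

### Method

We use Leray's contradiction argument, together with the idea of [11] of estimating the gradient of the head pressure $\Phi=p+\frac12|u|^2$ between two of its levels. We obtain this estimate by testing the three-dimensional equations with functions of $\Phi$.

For Dirichlet data, these test functions must be continued by constants up to the boundary. A finite symmetry permits this, through a logarithmic inequality of Brezis–Gallouet type [3]. For Navier data no continuation is needed.

## 2. Preliminaries

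We write $\|\cdot\|_q$ for the $L^q$ norm and $d=\operatorname{dist}(\cdot,\partial\Omega)$. Let $V$ be the space of solenoidal fields in $H_0^1(\Omega)$. Both spaces carry the norm $\|\nabla\cdot\|_2$. For standard facts on solenoidal extensions, pressures and interior regularity, see [6]. Symmetric extensions are obtained by averaging over the group.

**Lemma 2.1.** *Let the data be admissible and $G$-symmetric. Let $U\in H^1$ be a $G$-symmetric solenoidal extension of $a$, and let $J>0$. Suppose that for no $\lambda\in[0,1]$ do the data $(\lambda a,\lambda f)$ have a $G$-symmetric solution with $\|\nabla(u-\lambda U)\|_2=J$. Then $(a,f)$ has a $G$-symmetric solution with $\|\nabla(u-U)\|_2<J$.*

*Proof.* The equation for $w=u-\lambda U$ has the form $w=T(\lambda,w)$, where $T:[0,1]\times V\to V$ is compact and commutes with $G$. Since $\langle T(0,w),w\rangle_V=0$, the Leray–Schauder degree at $\lambda=0$ on the $G$-symmetric ball of radius $J$ is $1$. Homotopy invariance gives the result. ∎

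We use the following consequence of the div–curl theorem [4]. Suppose that $u\in H^1(\Omega')$ is solenoidal, $\pi\in L^2(\Omega')$, and $-\Delta\pi=\partial_iu_j\,\partial_ju_i$. Then
$$\|\pi\|_{W^{2,1}(\Omega'')}\le C\big(\|u\|_{H^1(\Omega')}^2+\|\pi\|_{L^2(\Omega')}\big),\qquad\Omega''\Subset\Omega'.\tag{2.1}$$
To see this, extend $u$ from a ball to a compactly supported solenoidal field. The source then lies in the Hardy space, its Newtonian potential lies in $W^{2,1}_{\rm loc}$, and the remainder is harmonic in the ball.

An *Euler flow* is a field $v\in V$ such that $\int(v\cdot\nabla v)\cdot\eta=0$ for all $\eta\in V$. We extend it by zero. The constancy of its boundary pressure is due to Kapitanskii–Pileckas and to Amick; see [10].

**Lemma 2.2.** *An Euler flow satisfies $v\cdot\nabla v+\nabla p=0$ in $\mathbb R^3$, with $p\in W^{2,1}_{\rm loc}(\mathbb R^3)$. The pressure equals a constant $p_j$ on each $O_j$, and*
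$$\|p-p_0\|_{L^3(\mathbb R^3)}\le C_0\|\nabla v\|_2^2.\tag{2.2}$$

*Proof.* Let $b\in C_c^\infty(\mathbb R^3;\mathbb R^3)$. Take cutoffs $\chi_\delta\in C_c^\infty(\Omega)$ equal to $1$ on $\{d>\delta\}$, with $|\nabla\chi_\delta|\le C/\delta$. Testing with $\operatorname{curl}(\chi_\delta b)$ and using Hardy's inequality gives
$$\Big|\int(v\cdot\nabla v)\cdot\operatorname{curl}b\Big|\le C\int_{\{d\le\delta\}}\frac{|v|}{d}|\nabla v|\to0.$$
Hence $v\cdot\nabla v\in L^{3/2}$ is a gradient in $\mathbb R^3$, and it vanishes outside $\Omega$. Now apply (2.1) and the Calderón–Zygmund estimate to $-\Delta(p-p_0)=\partial_i\partial_j(v_iv_j)$. ∎

**Lemma 2.3** (Leray's argument). *If admissible $G$-symmetric data have no $G$-symmetric solution, then there is a $G$-symmetric Euler flow with*
$$\|\nabla v\|_2\le1,\qquad\sum_{j\ge1}|F_j|\,|p_j-p_0|\ge1.$$

*Proof.* Lemma 2.1 gives solutions $kw_k+\lambda_kU$ with $\|\nabla w_k\|_2=1$. Along a subsequence, $w_k\rightharpoonup v$ in $V$ and $\lambda_k\to\lambda$. Dividing the equation by $k^2$ shows that $v$ is an Euler flow. Testing it with $w_k/k$ gives, in the limit,
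$$1=\lambda\int(v\cdot\nabla v)\cdot U=-\lambda\sum_jp_jF_j=-\lambda\sum_{j\ge1}(p_j-p_0)F_j.\qquad∎$$

We identify axisymmetric objects with their sections in the half-plane $\Pi=\{(r,z):r>0\}$ or its closure. An axisymmetric solenoidal field $v\in H^1(\mathbb R^3)$ supported in $B_R$ has the stream function
$$\psi(r,z)=\int_0^rs\,v_z(s,z)\,ds,\qquad\psi_r=rv_z,\quad\psi_z=-rv_r.$$
It belongs to $W^{2,2}_{\rm loc}(\Pi)$ and vanishes outside $B_R$. The trace inequality on horizontal planes gives $|\psi|\le Cr$.

## 3. Axisymmetric Euler flows

In this section $\Omega$ and the Euler flow $v$ are axisymmetric. Then $p\in W^{2,1}_{\rm loc}(\Pi)$ is continuous on $\Pi$. We use precise representatives of $v$ and of $\Phi=p+\frac12|v|^2$. We quote two results.

* **Morse–Sard property** [2]. Almost every level set of a $W^{2,1}$ function on a bounded planar Lipschitz domain is a finite disjoint union of $C^1$ Jordan curves and arcs ending on the boundary. For $s\ne0$ our set $\{\psi=s\}$ is compact in $\Pi$, so only Jordan curves occur.
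* **Bernoulli law** [10, §3], applied in $B_R$. There is a set $\mathcal N\subset\Pi$ with $\mathcal H^1(\mathcal N)=0$ such that $\Phi$ is constant on $K\setminus\mathcal N$ whenever $K\subset\Pi$ is compact and connected and $\psi|_K$ is constant.

We enlarge $\mathcal N$ so that $\Phi=p+\frac12|v|^2$ holds at every point outside it. Call a horizontal or vertical line in $\Pi$ *good* if it misses $\mathcal N$ and $v,\Phi$ are locally absolutely continuous on it. Almost every line is good. Everything below remains valid if a further null family of lines is discarded.

**Lemma 3.1.** *For each $\sigma\in(0,R)$ there is a compact set $X\subset\Pi$ with these properties:*

* *the interior of $X$ contains $[\sigma,R)\times(-R,R)$;*
* *every point of $\partial X$ lies on an arc on which $|\Phi-p_0|\le\sigma$ outside $\mathcal N$.*

*Moreover, $p_j=p_0$ whenever $\bar O_j$ meets the axis.*

*Proof.* We follow ideas of [10]. Almost everywhere on $\{\psi=0\}$ we have $v_r=v_z=0$, and therefore $\partial_zp=0$ and $\partial_rp=v_\theta^2/r$. Sobolev functions that agree on a set have equal gradients almost everywhere on it. Thus $\partial_z(v_\theta^2)/r=\partial_r\partial_zp=0$ there, and
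$$\partial_z\Phi=0\quad\text{a.e. on }\{\psi=0\}.$$
We can therefore choose a good line $L=\{r=r_0\}$ with $r_0<\sigma$, and then a small $s>0$, such that
$$\int_{L\cap\{|\psi|\le s\}}|\partial_z\Phi|\,dz\le\sigma\tag{3.1}$$
and $\{|\psi|=s\}$ is a finite disjoint union of Jordan curves.

Let $\Delta_i$ be the maximal closed discs bounded by these curves. They are disjoint. Their complement in $\Pi$ is connected and misses $\{|\psi|=s\}$, so $|\psi|<s$ on it.

Put $T=L\setminus\bigcup_i\operatorname{int}\Delta_i$. Each component of $L\setminus T$ has both endpoints on one curve $\partial\Delta_i$. By the Bernoulli law, $\partial_z\Phi$ has integral zero over that component. Since $\Phi=p_0$ for large $|z|$, (3.1) gives $|\Phi-p_0|\le\sigma$ on $T$. By the Bernoulli law again, the same bound holds on $\partial\Delta_i\setminus\mathcal N$ whenever $\Delta_i$ meets $L$. The required set is
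$$X=\big([r_0,R]\times[-R,R]\big)\cup\bigcup_{\Delta_i\cap L\ne\emptyset}\Delta_i.$$

Finally, let $j\ge1$ and suppose that $\bar O_j$ meets the axis. The section of $O_j$ in $\Pi$ is open and connected. For small $\sigma$ it has points both inside and outside $X$, so it meets $\partial X$. Hence $|p_j-p_0|\le\sigma$ for all small $\sigma$. ∎

The next lemma gives the region on which we shall use functions of the head pressure.

**Lemma 3.2.** *Let $\sigma>0$. There exist an axisymmetric open set $W\Subset\Omega\setminus\{r=0\}$ and a locally constant function $c:\mathbb R^3\setminus W\to\{p_0,\dots,p_N\}$ such that:*

* *$c=p_j$ on $\bar O_j$;*
* *the section of $\partial W$ lies in finitely many good lines;*
* *$|\Phi-c|\le2\sigma$ on $\partial W$.*

*Proof.* We begin with a local claim. Let $K\subset\Pi$ be connected, with more than one point, and let $|\Phi-\alpha|\le\sigma$ on $K\setminus\mathcal N$. Then each $x\in\bar K\cap\Pi$ is the centre of arbitrarily small squares $Q$ with sides on good lines and with $|\Phi-\alpha|\le2\sigma$ on $\partial Q$.

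Indeed, let $Q_t$ have centre $x$ and half-side $t$. The Courant–Lebesgue argument gives
$$\int_0^{t_0}\big(\operatorname{osc}_{\partial Q_t}v\big)^2\,\frac{dt}{t}\le C\int_{Q_{t_0}}|\nabla v|^2\,dr\,dz<\infty.$$
So the oscillation of $v$ tends to zero along a sequence of squares with good sides. Their boundaries eventually meet $K$, at points where $|v|^2=2(\Phi-p)$ is bounded. Since $p$ is continuous, the oscillation of $\Phi$ also tends to zero. This proves the claim.

Call $j$ *axial* if $\bar O_j$ meets the axis. Decrease $\sigma$ so that every non-axial $\bar O_j$ lies in $\{r>\sigma\}$, and take $X$ from Lemma 3.1. The compact sets
$$K_0=\partial X\cup\Big(X\cap\bigcup_{j\text{ axial}}\bar O_j\Big),\qquad K_j=\bar O_j\quad(j\text{ non-axial})$$
are pairwise disjoint. The claim applies at every point of $K_j$ with $\alpha=p_j$, including $j=0$.

Cover each $K_j$ by the interiors of finitely many such closed squares, and let $S_j$ be their union. Enlarge $S_0$ by adding $\bar\Pi\setminus\operatorname{int}X$. If the squares are small, the closed sets $S_j$ are disjoint. Take $W=\bar\Pi\setminus\bigcup S_j$ and $c=p_j$ on $S_j$. Then $\bar W\subset X\setminus\bigcup K_j$, and every point of $\partial W$ lies on the boundary of a chosen square. ∎

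For $C^1$ flows, the following fact is due to Jiu and Xin [9].

**Lemma 3.3.** *If $v_\theta=0$, then $v=0$.*

*Proof.* Normalize $p_0=0$. In the cylindrical frame, $\partial_rp/r$ is an entry of $\nabla^2p$ and $v_r/r$ is an entry of $\nabla v$. Hence
$$\iint_\Pi\big(|\partial_rp|+v_r^2/r\big)\,dr\,dz<\infty.$$
In particular, as $r\to0$, $p(r,\cdot)$ converges almost everywhere and in $L^1(\mathbb R)$ to a function $q$.

For each $\sigma$, every good horizontal line with $|z|<R$ meets $\partial X$ at a point with $r<\sigma$. At that point $p\le\Phi\le\sigma$. Thus $q\le0$.

The radial Euler equation is $\partial_r(p+v_r^2)+\partial_z(v_rv_z)+v_r^2/r=0$. For almost every $t>0$ it gives
$$\int_{\mathbb R}(p+v_r^2)(t,z)\,dz=\iint_{r>t}\frac{v_r^2}{r}\,dr\,dz.$$
Let $t\to0$ along a sequence on which $\int v_r^2(t,z)\,dz\to0$. We obtain $v_r=0$. Therefore $\psi_z=0$, so $\psi=0$ and $v=0$. ∎

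## 4. Proof of Theorem 1

Let $G\supset\mathbb Z_m$ be the symmetry group to be preserved.

### Step 1. Reductions and extension of the data

By averaging, we may take $f_1$ to be $G$-symmetric. Absorbing its gradient part into the pressure, we may also assume $\operatorname{div}f_1=0$.

It suffices to treat $f_2:=f-f_1\in L^2$. Indeed, the solution obtained will have an $H^1$ bound depending only on $\Omega,m,\varepsilon$. A general $f_2$ is an $H^{-1}$ limit of symmetric $L^2$ fields of $H^{-1}$ norm at most $\varepsilon$, and we can then pass to a weak limit of solutions.

Let $Z\in V$ solve the Stokes problem with force $f_2$, so that $\|\nabla Z\|_2\le\varepsilon$. (A related correction for rough forces appears in [17].)

Let $\mathcal B$ be Bogovskiĭ's right inverse of the divergence. For mean-zero $h\in L^2(\Omega)$ it satisfies [8]
$$\|\mathcal Bh\|_{H_0^1}\le C\|h\|_2,\qquad\|\mathcal Bh\|_3\le C\|h\|_{(W^{1,3/2}(\Omega))^*}.\tag{4.1}$$
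After averaging, $\mathcal B$ commutes with all orthogonal symmetries of $\Omega$. Let $a^\sharp$ be the harmonic extension of $a$, and put
$$M=me^{\varepsilon m},\qquad A'=(1-M^{12}d)_+\,a^\sharp,\qquad A=A'-\mathcal B\operatorname{div}A'.$$
Then $A$ is a $G$-symmetric solenoidal extension of $a$. The support of $A'$ has measure at most $CM^{-12}$, so
$$\|A'\|_3\le CM^{-2}\|a^\sharp\|_6\le C/M,\qquad\|A\|_{H^1}\le CM^{13}.\tag{4.2}$$

We claim that, for small $\varepsilon$, Lemma 2.1 applies with $U=A+Z$ and $J=M^{30}$. This proves the theorem.

### Step 2. The contradiction sequence

Suppose the claim fails along sequences $\varepsilon_k\to0$, $m_k\ge1/\varepsilon_k$ and $\lambda_k\in[0,1]$. We pass to subsequences freely and often omit the index $k$.

For $\xi\in W^{1,3/2}(\Omega)$,
$$\int_\Omega\xi\operatorname{div}A_k'=\int_{\partial\Omega}\xi\,a_k\cdot n-\int_\Omega A_k'\cdot\nabla\xi.$$
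The trace map $W^{1,3/2}(\Omega)\to L^{3/2}(\partial\Omega)$ is compact. By (1.3), (4.1) and (4.2), the sequence $A_k$ is therefore precompact in $L^3(\Omega)$.

Absorb the factor $\lambda_k$ into $a,f_1,f_2,A,Z$ and $U$. We may assume that $A_k\to A_\infty$ in $L^3$. We may also assume that the fluxes $F_j^k$ converge to numbers $F_j$ with sum zero.

Put $\nu=1/J$ and multiply the solution by $\nu$. We obtain fields
$$u=w+\nu U,\qquad y=w+\nu A,\qquad w\in V,\quad\|\nabla w\|_2=1,$$
and a $\mathbb Z_m$-invariant mean-zero pressure $\pi$, satisfying
$$-\nu\Delta y+u\cdot\nabla u+\nabla\pi=\nu^2f_1.\tag{4.3}$$
Our choices give
$$\nu+\nu\|A\|_{H^1}^2+\nu\|f_1\|_2+\|Z\|_{H^1}\to0,\qquad\frac{\log(1/\nu)}m\to0.\tag{4.4}$$

The fields $w,u,y$ have a common weak $H^1$ limit $v$, which is an Euler flow. It is axisymmetric because $m_k\to\infty$.

By (4.3), $\pi$ is bounded in $L^2(\Omega)$. By (2.1), it is bounded in $W^{2,1}_{\rm loc}(\Omega)\subset W^{1,3/2}_{\rm loc}(\Omega)$. Choose the additive constant in the Euler pressure $p$ so that $\pi\rightharpoonup p$ in $W^{1,3/2}_{\rm loc}(\Omega)$.

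Write $\zeta=\operatorname{curl}y$. By (4.3), $\nu\Delta y=-\nu\operatorname{curl}\zeta$ is bounded in $L^{3/2}_{\rm loc}$. Therefore
$$\|y\|_{W^{2,3/2}(\Omega')}\le\frac{C(\Omega')}{\nu}\quad(\Omega'\Subset\Omega),\qquad\nu\operatorname{curl}\zeta\rightharpoonup0\ \text{ in }L^{3/2}_{\rm loc}.\tag{4.5}$$

For each $k$, interior regularity gives $u,y\in H^2_{\rm loc}$, and hence $\Delta\pi\in L^3_{\rm loc}$. Thus
$$\Phi_k:=\pi+\tfrac12|y|^2$$
belongs to $H^2_{\rm loc}(\Omega)$ and is continuous. We may assume that $\Phi_k\to\Phi$ almost everywhere.

### Step 3. Uniform convergence on surfaces of revolution

Let $I'\times I$ be a closed rectangle in the section of $\Omega$ in $\Pi$. Its coordinates $(t,s)$ may be either $(r,z)$ or $(z,r)$. Put $\Sigma=I\times(\mathbb R/2\pi\mathbb Z)$.

Let $h(s,\theta)$ be $2\pi/m$-periodic in $\theta$, with angular mean $\bar h(s)$. For large $m$ and small $\nu$ we claim that
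$$\sup_\Sigma|h-\bar h|\le\frac Cm\|h\|_{W^{2,1}(\Sigma)},\tag{4.6}$$
$$\sup_\Sigma|h-\bar h|\le C\Big(\frac{\log(1/\nu)}m\Big)^{1/2}\|h\|_{H^1(\Sigma)}+C\nu^2\|h\|_{W^{2,3/2}(\Sigma)}.\tag{4.7}$$

For (4.6), use $|h-\bar h|\le m^{-1}\int_0^{2\pi}|\partial_\theta h|\,d\theta$ and the embedding $W^{1,1}(I)\subset L^\infty(I)$.

For (4.7), it suffices to bound the oscillation of $h$ on a square $S\subset\Sigma$ of side $2\pi/m$. Let $h_S$ be its mean on $S$. In the estimate
$$|h(x)-h_S|\le C\int_S\frac{|\nabla h(x')|}{|x-x'|}\,dx',$$
split the integral at $|x-x'|=\nu^3$. Hölder's inequality gives
$$|h(x)-h_S|\le C\sqrt{\log(1/\nu)}\,\|\nabla h\|_{L^2(S)}+C\nu^2\|\nabla h\|_{L^6(S)}.$$
By periodicity, $\|\nabla h\|_{L^2(S)}^2\le m^{-1}\|\nabla h\|_{L^2(\Sigma)}^2$. Also $W^{2,3/2}(\Sigma)\subset W^{1,6}(\Sigma)$. This proves (4.7).

Apply (4.6) to $\pi$ and (4.7) to the cylindrical components of $y$, and integrate over $t\in I'$. By (4.4), (4.5) and the $W^{2,1}_{\rm loc}$ bound on $\pi$, the resulting right sides tend to zero.

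The angular means of these functions are bounded in $W^{1,3/2}(I'\times I)$. They converge in $L^1$ to $p$ and to the components of $v$. To their differences from these limits, apply
$$\sup_I|q|\le\delta^{-1}\|q\|_{L^1(I)}+\delta^{1/3}\|q'\|_{L^{3/2}(I)}.$$
Integrate in $t$, let $k\to\infty$, and then let $\delta\to0$. Altogether,
$$\int_{I'}\sup_\Sigma\big(|y_k-v|+|\pi_k-p|\big)\,dt\to0.$$

Take a diagonal subsequence over rectangles with rational corners, and discard a null family of lines. We obtain the following statement.

**(U)** *For every good line, $\Phi_k\to\Phi$ locally uniformly on the part lying in $\Omega\setminus\{r=0\}$ of the surface of revolution generated by that line.*

### Step 4. A renormalized energy identity

Let $g:\mathbb R\to[0,1]$ be smooth and nondecreasing, with $g'$ compactly supported in $\mathbb R\setminus\{p_0,\dots,p_N\}$. Let $\hat g$ be a primitive of $g$.

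Choose $\sigma$ so that $g'=0$ on every interval $[p_j-3\sigma,p_j+3\sigma]$, and take $W,c$ from Lemma 3.2. By (U), $|\Phi_k-c|<3\sigma$ on $\partial W$ for large $k$.

For smooth $\gamma$ with $\operatorname{supp}\gamma'\subset\operatorname{supp}g'$, define
$$[\gamma]_k=\begin{cases}\gamma(\Phi_k)&\text{in }W,\\ \gamma(c)&\text{in }\mathbb R^3\setminus W.\end{cases}$$
This function is locally constant near $\partial W$. Hence it lies in $W^{1,6}_{\rm loc}(\mathbb R^3)$, and its gradient is $1_W\gamma'(\Phi_k)\nabla\Phi_k$.

Put $\phi=\phi_k=[g]_k$. We shall prove
$$\lim_{k\to\infty}\Big(\int_\Omega\phi_k|\operatorname{curl}w_k|^2+\int_Wg'(\Phi_k)|\nabla\Phi_k|^2\Big)=-\sum_j\hat g(p_j)F_j.\tag{4.8}$$

Fix a smooth function $\phi^0$ equal to $g(p_j)$ near each $\bar O_j$. The functions $\phi_k-\phi^0$ are bounded, converge almost everywhere, and are supported in a fixed compact subset of $\Omega$. Consequently
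$$(\phi_k-\phi^0)A_k\ \text{ and }\ (\phi_k-\phi^0)U_k\ \text{ converge in }L^3\text{ to the same limit.}\tag{4.9}$$

Test (4.3) with $\phi w/\nu\in H_0^1$. The force contributes $o(1)$. By (4.4), the viscous, convective and pressure terms are, respectively,
$$\int\zeta\cdot\operatorname{curl}(\phi w)=\int\phi|\operatorname{curl}w|^2+\int(w\times\zeta)\cdot\nabla\phi+o(1),$$
$$\frac1\nu\int\phi\,(u\cdot\nabla u)\cdot w=-\frac1{2\nu}\int\big(|y|^2-\nu^2|A|^2\big)u\cdot\nabla\phi-\int\phi\,A\cdot(u\cdot\nabla w)+o(1),$$
$$-\frac1\nu\int\pi\,w\cdot\nabla\phi=-\frac1\nu\int\pi\,u\cdot\nabla\phi+\int\pi\,U\cdot\nabla\phi.$$
In the second line we expanded $\nabla u=\nabla w+\nu\nabla A+\nu\nabla Z$. The first two parts were integrated by parts, and the third contributes $o(1)$. Adding the three lines gives
$$\int\phi|\operatorname{curl}w|^2+I_1+I_2+I_3=o(1),\tag{4.10}$$
where
$$I_1=\int\Big(w\times\zeta+\frac\nu2|A|^2u\Big)\cdot\nabla\phi,\qquad I_2=-\frac1\nu\int\Phi_k\,u\cdot\nabla\phi,$$
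$$I_3=\int\pi\,U\cdot\nabla\phi-\int\phi\,A\cdot(u\cdot\nabla w).$$

*The term $I_1$.* Equation (4.3) and the identity $\frac12\nabla|y|^2=y\cdot\nabla y+y\times\zeta$ give
$$w\times\zeta+\frac\nu2|A|^2u=\nabla\Phi_k+\nu\operatorname{curl}\zeta+Y,$$
where
$$Y=-\nu A\times\zeta+u\cdot\nabla u-y\cdot\nabla y-\nu^2f_1+\frac\nu2|A|^2u.$$
The field $\operatorname{curl}\zeta$ is orthogonal to $\nabla\phi$, because $\nabla\phi$ has compact support in $\Omega$. By (4.4), $Y\to0$ in $L^1$. Moreover,
$$\operatorname{div}Y=\nu A\cdot\operatorname{curl}\zeta-\nu\zeta\cdot\operatorname{curl}A+\big(\partial_iu_j\partial_ju_i-\partial_iy_j\partial_jy_i\big)+\nu A\cdot(u\cdot\nabla A).$$
The last three terms tend to zero in $L^1$. The integral of the first against $\phi-\phi^0$ tends to zero by (4.5) and (4.9). Hence
$$\int Y\cdot\nabla\phi=\int Y\cdot\nabla\phi^0-\int(\phi-\phi^0)\operatorname{div}Y\to0.$$
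It follows that $I_1=\int_Wg'(\Phi_k)|\nabla\Phi_k|^2+o(1)$.

*The term $I_2$.* Put $\gamma(s)=sg(s)-\hat g(s)$, so that $\gamma'=sg'$ and $\Phi_k\nabla\phi=\nabla[\gamma]_k$. Since $u=\nu a$ on $\partial\Omega$,
$$I_2=-\sum_j\gamma(p_j)F_j^k.$$

*The term $I_3$.* Integration by parts gives
$$I_3=\int\pi\,U\cdot\nabla\phi^0-\int\phi^0A\cdot(u\cdot\nabla w)-\int(\phi-\phi^0)\big(U\cdot\nabla\pi+A\cdot(u\cdot\nabla w)\big).$$
We have $u\cdot\nabla w\rightharpoonup v\cdot\nabla v=-\nabla p$ in $L^{3/2}(\Omega)$, and $\nabla\pi\rightharpoonup\nabla p$ in $L^{3/2}_{\rm loc}$. So the last integral tends to zero by (4.9), and
$$I_3\to\int A_\infty\cdot\nabla(\phi^0p)=\lim_k\int A_k\cdot\nabla(\phi^0p)=\sum_jg(p_j)p_jF_j.$$

Substituting these three results into (4.10) proves (4.8).

### Step 5. The contradiction

Taking $g\equiv1$ in (4.8) gives $1=-\sum p_jF_j$. So the $p_j$ are not all equal. Let $P=\max p_j$, and let $t>0$ be so small that no $p_j$ lies in $[P-2t,P)$.

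Choose $g$ with $g=0$ below $P-2t$, $g=1$ above $P-t$, and $0\le g'\le2/t$. With $\hat g(s)=\int_{-\infty}^sg$, we have $0\le\hat g(p_j)\le2t$. Thus (4.8) gives
$$\limsup_k\int|\nabla\phi_k|^2\le\frac2t\cdot2t\sum_j|F_j|=4\sum_j|F_j|.$$

The function $\phi_k$ equals $1$ on one of the sets $O_j$ and $0$ on another. Poincaré's inequality in $B_R$ therefore gives $\int|\nabla\phi_k|\ge c_0$, where $c_0>0$ is independent of $k$ and $t$.

On the other hand, $\nabla\phi_k$ vanishes outside $\Omega\cap\{P-2t\le\Phi_k\le P-t\}$. By Cauchy–Schwarz and the almost everywhere convergence of $\Phi_k$,
$$c_0^2\le4\Big(\sum_j|F_j|\Big)\,\big|\Omega\cap\{P-2t\le\Phi\le P-t\}\big|.$$
The right side tends to zero as $t\to0$. This contradiction proves Theorem 1. ∎

## 5. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Suppose the theorem fails. Lemma 2.3 gives $m_k\to\infty$ and $\mathbb D_{m_k}$-symmetric Euler flows $v_k$ with
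$$\|\nabla v_k\|_2\le1,\qquad p_0^k=0,\qquad\sum_j|p_j^k|\ge1/\Lambda.$$
By (2.2), a subsequence satisfies $v_k\rightharpoonup v$ in $V$ and $p^k\rightharpoonup p$ in $L^3(\mathbb R^3)$. The limit is an Euler flow with pressure $p$, and $\sum_j|p_j|\ge1/\Lambda$ while $p_0=0$.

The field $v$ is axisymmetric and symmetric under $x_2\mapsto-x_2$, so $v_\theta=0$. Lemma 3.3 gives $v=0$. Then $p$ is constant, a contradiction. ∎

Theorem 3 rests on the following quantitative form of the pressure equality in [10].

**Proposition 5.1.** *If $v$ is a $\mathbb Z_m$-symmetric Euler flow and $j\in\mathcal A$, then*
$$|p_j-p_0|\le C_1(R,\rho)\,m^{-1/6}\|\nabla v\|_2^2.$$

*Proof.* Normalize $\|\nabla v\|_2=1$ and $p_0=0$. All constants below depend only on $R$ and $\rho$. Let $b$ and $\bar\Phi$ be the averages of $v$ and $\Phi$ over all rotations about the axis, and put $\tilde v=v-b$.

Wirtinger's inequality in $\theta$ gives $\|\tilde v\|_2\le C/m$. Interpolation with $L^6$ then gives $\|\tilde v\|_3\le Cm^{-1/2}$. Averaging the equation $\nabla\Phi=v\times\operatorname{curl}v$ yields
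$$\nabla\bar\Phi=b\times\operatorname{curl}b+E,\qquad\|E\|_{6/5}\le Cm^{-1/2},$$
where $E$ is the average of $\tilde v\times\operatorname{curl}\tilde v$.

Put $b'=b_re_r+b_ze_z$, $\alpha=rb_\theta$ and $\omega=(\operatorname{curl}b)_\theta$. The meridian and angular parts of the averaged equation are
$$\nabla\bar\Phi=\omega\,b'\times e_\theta+\frac{\nabla(\alpha^2)}{2r^2}+E_re_r+E_ze_z,\qquad b'\cdot\nabla\alpha=rE_\theta.\tag{5.1}$$

Let $\psi$ be the stream function of $b$, and let $0<\delta\le1$. Choose smooth cutoffs with values in $[0,1]$ as follows:

* $\chi(r)=1$ for $r\le\rho/4$, and $\chi(r)=0$ for $r\ge\rho/2$;
* $\eta(s)=1$ for $|s|\le\delta$, $\eta(s)=0$ for $|s|\ge2\delta$, and $|\eta'|\le2/\delta$.

The field
$$Y=\chi\,\eta'(\psi)\,b'+\frac{\chi'}r\,\eta(\psi)\,e_z$$
has stream function $\chi\eta(\psi)$, so it is solenoidal. It vanishes for $r\ge\rho/2$. It also vanishes near the axis, because $|\psi|\le Cr$.

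Let $(0,0,z_j)$ be the centre of the ball in $O_j$. We integrate over the cylinder $\{r<\rho/2,\ z_j<z<R\}$. Near its base, $b=0$, $\psi=0$ and $\bar\Phi=p_j$. Near its top, $b=0$ and $\bar\Phi=0$. The divergence theorem and (5.1) give
$$2\pi p_j=\int Y\cdot\nabla\bar\Phi=\int\frac{\chi'}r\eta(\psi)b_r\omega+\int\frac{Y\cdot\nabla(\alpha^2)}{2r^2}+\int Y\cdot E=:T_1+T_2+T_3.$$

First, $|T_3|\le\|Y\|_6\|E\|_{6/5}\le C\delta^{-1}m^{-1/2}$.

Next, let $H(s)=\int_0^s\eta^2$, so that $|H|\le2\delta$. On almost every vertical line,
$$\int_{\mathbb R}\eta(\psi)^2\psi_z^2\,dz=-\int_{\mathbb R}H(\psi)\psi_{zz}\,dz\le2\delta\int_{\mathbb R}|\psi_{zz}|\,dz.$$
Integrate over $\rho/4<r<\rho/2$ and use $\psi_z=-rb_r$. This bounds the $L^2$ norm of $\eta(\psi)b_r$ on that region by $C\delta^{1/2}$. Hence $|T_1|\le C\delta^{1/2}$.

Finally, put $q(r)=\int_r^\infty\chi(s)s^{-3}\,ds$, so that $0\le r^2q\le\frac12$. Both $Y$ and $\eta'(\psi)b'$ are solenoidal and vanish near the axis. Two integrations by parts and the second equation in (5.1) give
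$$T_2=\int\frac{\alpha^2}{r^3}\chi\,\eta'(\psi)b_r=-\int\alpha^2\eta'(\psi)\,b'\cdot\nabla q=2\int r^2q\,\eta'(\psi)\,b_\theta E_\theta.$$
So $|T_2|\le C\delta^{-1}m^{-1/2}$. Taking $\delta=m^{-1/3}$ completes the proof. ∎

**Proof of Theorem 3.** Suppose there is no solution, and take $v$ from Lemma 2.3. For $j\in\mathcal A$, use Proposition 5.1. For the other $j\ge1$, (2.2) gives $|p_j-p_0|\le C_0|O_j|^{-1/3}$. Then (1.4) yields $\sum_{j\ge1}|F_j||p_j-p_0|<1$, a contradiction. ∎

## 6. Proof of Theorem 4

We first prove a rigidity lemma by the level-set method of Maz'ya and Talenti [15, 16].

**Lemma 6.1.** *Let $\Phi\in W^{1,1}(\Omega)$. Suppose that, for some constant $C$ and all $t\in\mathbb R$, $h>0$,*
$$\int_{\{t<\Phi<t+h\}}|\nabla\Phi|^2\le Ch\int_{\partial\Omega}(\Phi-t)_+.\tag{6.1}$$
*Then $\Phi$ is constant.*

*Proof.* Suppose not. Choose $t_0$ strictly between $\operatorname{ess\,inf}\Phi$ and $t_*=\operatorname{ess\,sup}\Phi\le\infty$. For $t_0\le t<t_*$, put
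$$\mu(t)=|\{\Phi>t\}|,\qquad I(t)=\int_{\{\Phi>t\}}|\nabla\Phi|.$$
By the coarea formula, $I$ is absolutely continuous, and $-I'(t)$ is the perimeter of $\{\Phi>t\}$ in $\Omega$. Since $0<\mu(t)\le\mu(t_0)<|\Omega|$, the relative isoperimetric inequality gives $-I'\ge c\mu^{2/3}$ almost everywhere. In particular $I>0$. Also $I(t)\to0$ as $t\uparrow t_*$.

The function $(\Phi-t)_+$ vanishes on a set of measure at least $|\Omega|-\mu(t_0)$. The trace and Poincaré inequalities therefore give $\int_{\partial\Omega}(\Phi-t)_+\le CI(t)$. By Cauchy–Schwarz and (6.1),
$$\big(I(t)-I(t+h)\big)^2\le Ch\,I(t)\big(\mu(t)-\mu(t+h)\big).$$
Thus $(I')^2\le CI\,(-\mu')$ almost everywhere, and
$$-\frac{I'}I\le C\,\frac{-\mu'}{-I'}\le C(-\mu')\mu^{-2/3}.$$
Integration yields $\log I(t_0)-\log I(t)\le C|\Omega|^{1/3}$. This contradicts $I(t)\to0$. ∎

### Reduction to an $H^1$ bound

For $\beta>0$, the Stokes problem with conditions (1.5) has a unique solution in $H^2\times(H^1/\mathbb R)$. It satisfies [1]
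$$\|u\|_{H^2}\le C\big(\|f\|_2+\|a_*\|_{H^{3/2}}+\|b_*\|_{H^{1/2}}\big).$$
Hence (1.1), (1.5), with all data multiplied by $\lambda\in[0,1]$, is a fixed point equation for a compact map on the solenoidal fields in $H^2$.

At $\lambda=0$, the energy identity shows that $u=0$ is the only solution. This remains true when the nonlinearity is multiplied by any factor in $[0,1]$. So the degree at $\lambda=0$ is $1$. Since
$$\|u\cdot\nabla u\|_2\le C\|u\|_{H^1}^{3/2}\|u\|_{H^2}^{1/2},$$
it suffices to bound all solutions in $H^1$, uniformly in $\lambda$.

### The rescaled equations

Suppose instead that there are solutions with parameters $\lambda_k\to\lambda$ and $H^1$ norms $1/\nu_k\to\infty$. Multiply the velocity by $\nu=\nu_k$ and the pressure by $\nu^2$. Then $\|u\|_{H^1}=1$. Put $\omega=\operatorname{curl}u$, and normalize $\Phi_k=p+\frac12|u|^2\in H^1$ to have mean zero. The equation becomes
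$$\nabla\Phi_k=u\times\omega-\nu\operatorname{curl}\omega+\nu^2\lambda_kf.\tag{6.2}$$

Let $\mathcal S\tau=\partial_\tau n$ be the shape operator of $\partial\Omega$. Differentiating $u\cdot n$ tangentially gives
$$\big((\nabla u+\nabla u^T)n\big)_\tau=\omega\times n+2\nabla_\tau(u\cdot n)-2\mathcal Su_\tau.$$
Put $K=\beta-2\mathcal S$ and $\tilde b=b_*-2\nabla_\tau a_*\in H^{1/2}$. The operator $K$ is uniformly positive definite, because $\beta>2\kappa$. The boundary conditions read
$$u\cdot n=\nu\lambda_ka_*,\qquad\omega\times n=-Ku_\tau+\nu\lambda_k\tilde b.\tag{6.3}$$

In particular, $\omega\times n$ is bounded in $H^{1/2}(\partial\Omega)$. Choose fields $Q_k$, bounded in $H^1(\Omega)$, with $Q_k\times n=\omega\times n$ on $\partial\Omega$. Then $\operatorname{curl}(\omega-Q_k)$ is orthogonal to all gradients. Hence
$$\Big|\int\operatorname{curl}\omega\cdot\nabla\xi\Big|\le C\|\nabla\xi\|_2\qquad(\xi\in H^1(\Omega)).\tag{6.4}$$

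By (6.2) and (6.4), $|\int\nabla\Phi_k\cdot\nabla\xi|\le C\|\nabla\xi\|_3$ for all $\xi\in W^{1,3}(\Omega)$. The Helmholtz decomposition of $L^3(\Omega)$ now shows that $\Phi_k$ is bounded in $W^{1,3/2}(\Omega)$. Along a subsequence, $\Phi_k\rightharpoonup\Phi$ in this space, with strong convergence in $L^1(\Omega)$ and in $L^1(\partial\Omega)$.

### The renormalized identity

Let $g$ be bounded, Lipschitz and piecewise $C^1$, with primitive $\hat g$. Put $\phi=g(\Phi_k)$. Multiply (6.2) by $\nabla\phi+\nu^{-1}\phi u$ and integrate. On the left, (6.3) gives
$$\frac1\nu\int\phi\,u\cdot\nabla\Phi_k=\lambda_k\int_{\partial\Omega}\hat g(\Phi_k)a_*.$$
On the right, use (6.3), (6.4) and the identities
$$\nabla\phi\cdot(u\times\omega)-\phi\,u\cdot\operatorname{curl}\omega=\operatorname{div}(\phi\,u\times\omega)-\phi|\omega|^2,\qquad(u\times\omega)\cdot n=u\cdot(\omega\times n).$$
For fixed $g$ we obtain
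$$\int\nabla\phi\cdot\nabla\Phi_k+\int\phi|\omega|^2+\int_{\partial\Omega}\phi\,Ku_\tau\cdot u_\tau=-\lambda_k\int_{\partial\Omega}\hat g(\Phi_k)a_*+O(\nu)\big(1+\|\nabla\phi\|_2\big).\tag{6.5}$$

Take $g(s)=\min\{(s-t)_+,h\}$ and $\hat g(s)=\int_{-\infty}^sg$. Then
$$\nabla\phi\cdot\nabla\Phi_k=|\nabla\phi|^2,\qquad0\le\hat g(s)\le h(s-t)_+.$$
The other two terms on the left of (6.5) are nonnegative. Absorb the error term and let $k\to\infty$. Weak lower semicontinuity gives (6.1) with $C=\|a_*\|_\infty$, which is finite because $H^{3/2}(\partial\Omega)\subset L^\infty(\partial\Omega)$. By Lemma 6.1 and the normalization of the mean, $\Phi=0$.

Now take $g\equiv1$ in (6.5). It gives
$$\int|\omega|^2+\int_{\partial\Omega}Ku_\tau\cdot u_\tau=-\lambda_k\int_{\partial\Omega}\Phi_ka_*+O(\nu)\to0.\tag{6.6}$$

Solenoidal fields satisfy
$$\|u\|_{H^1}\le C\big(\|\operatorname{curl}u\|_2+\|u_\tau\|_{L^2(\partial\Omega)}+\|u\cdot n\|_{H^{1/2}(\partial\Omega)}\big).$$
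This is the standard div–curl estimate with the term $\|u\|_2$ removed by compactness. The removal is valid because a curl-free solenoidal field with zero trace is harmonic and therefore vanishes.

By (6.3) and (6.6), the right side tends to zero. The left side equals $1$. This contradiction proves Theorem 4. ∎
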